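\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\eps}{\varepsilon}

\title{Multi-Point Functions of the 2D Discrete Gaussian, Villain and XY Models throughout the Massless Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of all spin correlations of the two-dimensional Villain and XY models at every temperature of the Berezinskii--Kosterlitz--Thouless phase, including the critical one. We do the same for the fractional charge correlations of the Discrete Gaussian model, at every temperature of its rough phase and in the optimal range of charges. After division by one-point functions, the correlations converge to the conformally covariant Coulomb gas formula, both in the plane and in bounded domains. In particular, the spin field converges to imaginary multiplicative chaos. Starting from the recently proved Gaussian limit of smeared heights, we reach microscopic observables without a renormalisation group expansion, by writing each correlation as the partition function of a one-dimensional chain indexed by the scales.
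\end{abstract}

\section{Introduction}

Let $G$ be a finite connected subgraph of $\Z^2$. We consider height functions $\sigma:V(G)\to2\pi\Z$, modulo a common shift, with weight $\prod_{xy\in E(G)}p(\sigma_y-\sigma_x)$, where either
\begin{equation}\label{eq:p}
p(u)=e^{-u^2/2\beta}\qquad\text{or}\qquad p(2\pi k)=I_k(b).
\end{equation}
The first choice is the Discrete Gaussian (DG) model at temperature $\beta$. In the second, $I_k$ is the modified Bessel function, and we speak of Bessel heights. The dual spin model has an angle $\theta$ on each face of $G$, and two adjacent faces interact through the weight $\sum_kp(2\pi k)e^{ik(\theta-\theta')}$. This is the Villain model at inverse temperature $\beta/4\pi^2$ in the first case, and the XY model at inverse temperature $b$ in the second. By the \emph{massless phase} we mean $\beta\ge\beta_c$, where $\beta_c$ is the roughening temperature, or $b\ge b_c$, where $b_c$ is the Berezinskii--Kosterlitz--Thouless (BKT) point of the XY model.

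According to \cite{Ber,KT}, in this whole phase the correlations of $e^{iq\theta}$ and of $e^{i\alpha\sigma}$ should be those of exponentials of a Gaussian free field. Fr\"ohlich and Spencer \cite{FS} proved polynomial bounds far from the transition, and \cite{AHPS,vEL,Lam} gave non-perturbative bounds. Exact asymptotics were obtained by the renormalisation group. Falco \cite{Fal} treated the Coulomb gas at small activity. Bauerschmidt, Park and Rodriguez \cite{BPR} found the scaling limit of the DG model for large $\beta$, and Park \cite{Par} found its multi-point functions for large $\beta$ and small charges. At sufficiently low spin temperature, \cite{OA1} obtained the limit of the Villain and XY spin fields in a square. In the same regime, Park and Wu \cite{PW} obtained the infinite volume two-point function of the Villain model and conjectured the multi-point formula.

For smeared heights, the perturbative restriction was removed in \cite{OA1,OA2}. Throughout the massless phase, the heights converge to a free field with covariance $\kappa(-\Delta)^{-1}$, where $\kappa\ge8\pi$, with equality at the transition. For the XY model, \cite{OA2} also identifies the decay exponent of the two-point function along an axis, and the companion papers \cite{OA3} give finer results at the point $b_c$. A Gaussian limit for smeared heights does not by itself control an insertion at a single site, whose effect accumulates over all scales. The purpose of this paper is to obtain the multi-point functions at every temperature of the massless phase.

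\subsection{Results}

\subsubsection*{Infinite volume functions.}

We treat two kinds of insertions, and attach a number $\gamma$ to each:
\begin{equation}\label{eq:ins}
\begin{aligned}
&\text{spins (Villain or XY):}&& O(y)=e^{iq\theta_y},&& q\in\Z,&&\gamma=2\pi q/\sqrt\kappa;\\
&\text{charges (DG):}&& O(y)=e^{i\alpha\sigma_y},&& |\alpha|<\tfrac12,&&\gamma=\alpha\sqrt\kappa .
\end{aligned}
\end{equation}
A zero boundary condition means that the outer face has angle $0$ in the first case, and that the boundary heights vanish in the second. Let $m_O(r)>0$ be the expectation of $O$ at the centre of the lattice disc of radius $r$ with zero boundary condition. We write $\langle\cdot\rangle_{\Z^2}$ for any infinite volume limit of free or zero boundary conditions. In each statement, $O_1,\dots,O_k$ are insertions of the same kind, and $m_j=m_{O_j}$.

\begin{theorem}\label{thm:plane}
Let the temperature be anywhere in the massless phase, and let $\sum_j\gamma_j=0$. If $y_1,\dots,y_k\in\R^2$ are distinct and $y_j^N$ are sites with $y_j^N/N\to y_j$, then
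\begin{equation}\label{eq:plane}
\lim_{N\to\infty}\frac{\big\langle\prod_jO_j(y_j^N)\big\rangle_{\Z^2}}{\prod_jm_j(N)}=\prod_{i<j}|y_i-y_j|^{\gamma_i\gamma_j/2\pi}.
\end{equation}
Moreover, for every insertion and every $\lambda>0$, we have $m_O(\lambda N)/m_O(N)\to\lambda^{-\gamma^2/4\pi}$.
\end{theorem}

\subsubsection*{Finite volume functions.}

Let $D$ be a bounded simply connected domain with smooth boundary. Write $\CR_D$ for its conformal radius, and $G_D(x,y)\sim-\frac1{2\pi}\log|x-y|$ for its Dirichlet Green function. Let $D_\delta\subset D$ be simply connected unions of faces of $\delta\Z^2$ that eventually contain each compact subset of $D$.

\begin{theorem}\label{thm:domain}
Let the temperature be anywhere in the massless phase. If $y_j^\delta\to y_j$, where $y_1,\dots,y_k\in D$ are distinct, then with zero boundary condition
\begin{equation}\label{eq:domain}
\lim_{\delta\to0}\frac{\big\langle\prod_jO_j(y_j^\delta)\big\rangle_{D_\delta}}{\prod_jm_j(1/\delta)}
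=F_D(y):=\prod_j\CR_D(y_j)^{-\gamma_j^2/4\pi}\prod_{i<j}e^{-\gamma_i\gamma_jG_D(y_i,y_j)} .
\end{equation}
\end{theorem}

The correlations decrease when the domain grows, so the theorem extends to Jordan domains by approximation from both sides. The limit is conformally covariant, with scaling dimensions $\pi q^2/\kappa$ for spins and $\kappa\alpha^2/4\pi$ for charges.

\subsubsection*{Implications.}

\begin{corollary}[Two-point functions]\label{cor:two}
Throughout the massless phase, as $|y|\to\infty$ in any direction,
\[
\langle\cos q(\theta_0-\theta_y)\rangle_{\Z^2}\sim\ell_q(|y|)\,|y|^{-2\pi q^2/\kappa},\qquad
\langle\cos\alpha(\sigma_0-\sigma_y)\rangle_{\Z^2}\sim\ell'_\alpha(|y|)\,|y|^{-\kappa\alpha^2/2\pi},
\]
where $\ell_q$ and $\ell'_\alpha$ are slowly varying. In particular, the critical Villain model has exponent $1/4$.
\end{corollary}

Let $\varphi$ be the free field with covariance $G_D$. For $\gamma^2<4\pi$, let $:\!e^{i\gamma\varphi}\!:$ be the imaginary multiplicative chaos with mean one \cite{JSW}.

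\begin{corollary}[Imaginary chaos]\label{cor:chaos}
Let $O$ be an insertion with $\gamma^2<4\pi$. For $O=e^{i\theta}$ this holds in the entire massless phase. Then, jointly for finitely many $f\in C_c(D)$, in law and with all moments,
\[
\frac{\delta^2}{m_O(1/\delta)}\sum_yf(y)O(y)\longrightarrow\int_Df\,\CR_D^{-\gamma^2/4\pi}:\!e^{i\gamma\varphi}\!:\,.
\]
\end{corollary}

\subsection{Remarks}

\subsubsection*{Normalisation.}
We do not identify the slowly varying factors, and we obtain no rate of convergence. However, \eqref{eq:plane} shows that $m_O(N)^2$ is asymptotic to the two-point function at distance $N$. So every known two-point asymptotic now extends to all multi-point functions. Together with \cite{PW}, Theorem~\ref{thm:plane} proves the pure power law for multi-point functions conjectured there. It also shows that the effective temperature in \cite{PW} does not depend on the charge. At the critical point of the XY model, the logarithmic correction of \cite{OA3} shows that $\ell_1$ is not constant.

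\subsubsection*{Range of the charges.}
The variable $e^{i\alpha\sigma}$ depends only on $\alpha$ modulo $1$. At $\alpha=\frac12$ it equals its own conjugate, so \eqref{eq:domain} fails there. Hence the range in \eqref{eq:ins} is optimal. Theorem~\ref{thm:plane} extends the cosine correlation formula of \cite{Par} to this range and to all $\beta\ge\beta_c$, although without the error term given there.

\subsection{Method}

Surround each insertion by circles of radii $R^n$. Decoupling the model along these circles factorises the correlation into contributions of annuli. The inequality of Regev and Stephens-Davidowitz \cite{RSD} shows that undoing the decoupling along one circle inserts a factor $\chi\in(0,1]$, which depends only on the two adjacent annuli. The correlation is thus expressed through the expectation of a product of nearest-neighbour factors in independent variables. If each factor has mean close to one, the recursion behind the Lov\'asz local lemma \cite{EL} shows that the chain forgets its microscopic end. The errors made at different scales need not be summable, which is why the critical point is included.

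Two estimates give the bound on the mean of $\chi$. Proposition~\ref{prop:mix} says that wiring the inside of a long annulus hardly affects the outside, whatever the boundary conditions. Proposition~\ref{prop:twist} computes the cost of forcing the heights to wind around a macroscopic hole. Related comparisons of pinned regions through massive bands appear in \cite{OA1,OA2}. We prove both propositions by planar percolation arguments, using the sign clusters of \cite{Lup,LO,Lam} and the crossing theorem of \cite{KST}. From the preprints \cite{OA1,OA2} we use only the statements recalled in Section~\ref{sec:ratios}.

\subsection{Notations}

To \emph{wire} a set of vertices is to require their heights to be equal. We write $\langle F,\omega\rangle=\sum_eF_e\omega_e$ for functions on oriented edges, and $\|F\|^2=\langle F,F\rangle$. On $\delta\Z^2$ we write $\sigma(f)=\delta^2\sum_xf(x)\sigma_x$. A \emph{polygon} is a connected finite union of dyadic squares with Lipschitz boundary. Subgraphs $G_\delta$ of $\delta\Z^2$ \emph{approximate} an open set $D$ if they lie within distance $o(1)$ of $D$ and eventually contain all edges in any compact subset of $D$. Constants $c,C>0$ may depend on the temperature.

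\section{Correlations as ratios of partition functions}\label{sec:ratios}

\subsection{Duality and comparison inequalities}

Let $\Lambda(G)$ be the lattice of gradients of height functions on $G$, where $G$ may have wired sets. For $v\in(2\pi\Z)^{E(G)}$, put
\[
\Phi_G(v)=\frac{\sum_{\omega\in\Lambda(G)+v}\prod_ep(\omega_e)}{\sum_{\omega\in\Lambda(G)}\prod_ep(\omega_e)} .
\]
Expand the spin weights in Fourier series and integrate the angles. This shows that the spin correlation with zero boundary condition equals $\Phi_G(v)$, where $v$ has circulation $2\pi q_j$ around the face $y_j$ and zero circulation around the other bounded faces. Free spins correspond to wiring the boundary of $G$.

More generally, let $\Lambda\subset\R^d$ be a lattice and let $T$ be a nonnegative quadratic form that is positive definite on the span of $\Lambda$. Set
\[
\Phi(v)=\sum_{\omega\in\Lambda+v}e^{-T(\omega)/2}\Big/\sum_{\omega\in\Lambda}e^{-T(\omega)/2},
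\]
and let $\E$ denote the centred Gaussian law on $\Lambda$. A \emph{stiffening} replaces $\Lambda$ by a sublattice or increases $T$. The following is proved in \cite{RSD}; see also \cite[Lemma~2.1]{OA1}.

\begin{lemma}\label{lem:rsd}
\begin{itemize}
\item[(a)] For real $v$, we have $0<\Phi(v)\le1$, and stiffening decreases $\Phi(v)$.
\item[(b)] Stiffening decreases $\E e^{\langle f,\omega\rangle}$ and $\Var\langle f,\omega\rangle$. It increases $\phi(f)=\E e^{i\langle f,\omega\rangle}>0$ and the probability of any set of homogeneous linear equations.
\item[(c)] We have $\log\E e^{\langle f,\omega\rangle}\ge\frac12\Var\langle f,\omega\rangle$ and $\phi(f)^2\phi(f')^2\le\phi(f+f')\phi(f-f')$.
\end{itemize}
\end{lemma}

Wiring vertices is a stiffening. So is adding edges, because an absent edge can be regarded as an independent coordinate.

\subsubsection*{Bessel heights.}
Following \cite{OA2}, replace each edge by $n$ bonds in series, each with the Gaussian weight $(b/2n)^{k^2}$ for an increment $2\pi k$. As $n\to\infty$, the total increment converges, with all exponential moments, to the law $e^{-b}I_k(b)$. On a fixed finite graph, Lemma~\ref{lem:rsd} therefore passes to Bessel heights for integer shifts and for observables of the original vertices. Whenever we use sign clusters, we work on the subdivided graph with $n$ large depending on the graph, and we let $n\to\infty$ first. No constant will depend on $n$. For the DG model, bonds are just edges.

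Making all edges independent and using Lemma~\ref{lem:rsd}(b) gives, for both models and uniformly in the graph,
\begin{equation}\label{eq:flow}
\E e^{\langle F,\nabla\sigma\rangle}\le e^{C\|F\|^2}\ \text{ if }\max_e|F_e|\le1,\qquad\text{and hence}\qquad
\big(\E|\langle F,\nabla\sigma\rangle|^s\big)^{1/s}\le C_s\|F\|\ \text{ for all }F .
\end{equation}

\subsection{Smeared heights}

Our input is the following theorem. It is proved in \cite[Sections~2--3]{OA1} for the DG model and in \cite[Sections~2--3]{OA2} for Bessel heights. In both papers, $\kappa$ is denoted by $a$.

\begin{theorem}\label{thm:input}
In the massless phase there is $\kappa>0$ such that the following hold on $Q\cap\delta\Z^2$ as $\delta\to0$, for every axis-parallel square $Q$.
\begin{itemize}
\item[(a)] With free boundary, $\log\E e^{\langle\nabla g,\nabla\sigma\rangle}\to\frac\kappa2\int_Q|\nabla g|^2$ for every $g$ smooth near $\overline Q$.
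\item[(b)] With zero boundary, $\E[\sigma(f)\sigma(f')]\to\kappa\iint fG_Qf'$ for $f,f'\in C_c^\infty(Q)$.
\end{itemize}
\end{theorem}

From (b) we use only that the limit is positive for nonzero $f,f'\ge0$. The next two lemmas follow from (a) by the cutting arguments of \cite{OA1,OA2}.

\begin{lemma}\label{lem:cut}
Let $G_\delta$ approximate a bounded open set $D$ with $|\partial D|=0$, and let $F$ be a continuous vector field on $\overline D$. Suppose that $|F_\delta|\le C\delta$, and that $F_\delta(x,x+\delta e)=\delta F(x)\cdot e+o(\delta)$ locally uniformly in $D$. Let $\E^s$ be the law in which the squares of a grid of mesh $s$ compactly contained in $D$ carry independent free models, and all other edges are independent. Then
\[
\limsup_{s\to0}\limsup_{\delta\to0}\log\E^se^{\langle F_\delta,\omega\rangle}\le\frac\kappa2\int_D|F|^2 .
\]
\end{lemma}

\begin{proof}
On each square, write $F_\delta$ as the gradient of a linear function plus a remainder of squared norm $o(s^2)$. Apply H\"older's inequality with the first exponent close to one. Use Theorem~\ref{thm:input}(a) for the linear part and \eqref{eq:flow} for the remainder. The other edges contribute $o(1)$ by \eqref{eq:flow}.
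\end{proof}

\begin{lemma}\label{lem:poly}
Let $\Omega$ be a polygon with free boundary. Tested against finitely many bounded piecewise continuous functions, $\sigma$ converges in law, modulo $2\pi\Z$, to $\varphi+\vartheta$. Here $\varphi$ is the mean-zero Neumann free field with covariance $\kappa(-\Delta_N)^{-1}$, and $\vartheta$ is an independent uniform constant. For mean-zero test functions, all moments converge.
\end{lemma}

\begin{proof}
Let $g$ be smooth on a square $Q\supset\Omega$. The variance of $\langle\nabla g,\nabla\sigma\rangle$ in $Q$ tends to $\kappa\int_Q|\nabla g|^2$. It is at most the sum of the variances in $\Omega$ and in $Q\setminus\Omega$. By Lemmas~\ref{lem:cut} and~\ref{lem:rsd}, these are asymptotically at most $\kappa\int_\Omega|\nabla g|^2$ and $\kappa\int_{Q\setminus\Omega}|\nabla g|^2$. So both bounds are attained. Lemmas~\ref{lem:cut} and~\ref{lem:rsd}(c) then give $\log\E e^{\langle\nabla g,\nabla\sigma\rangle}\to\frac\kappa2\int_\Omega|\nabla g|^2$ in $\Omega$.

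A mean-zero smear is the pairing of $\nabla\sigma$ with the gradient of the solution of a discrete Neumann problem. This gradient is approximated in $\|\cdot\|$ by gradients of smooth functions, so \eqref{eq:flow} gives the claim for mean-zero smears.

Finally, let $f$ have a nonzero integer total. Place $\Omega$ in a large free square, far from an axis of symmetry, and let $f'$ be the mirror image of $f$. By Lemma~\ref{lem:rsd}(b,c), $\phi_\Omega(f)^4$ is at most $\phi(f-f')$ computed in the large square. The Gaussian limit of the latter tends to $0$ as the distance between the supports grows. Hence $\phi_\Omega(f)\to0$, which identifies $\vartheta$.
\end{proof}

\section{Overview of the proof}\label{sec:overview}

We state the two key estimates and deduce the main theorems from them.

Fix a centre in $\R^2$ and radii $1\le r<R$. Consider a finite connected graph obtained from a subgraph of $\Z^2$ by wiring some sets. Its \emph{inner part} is $\{|x|\le r\}$ and its \emph{outer part} is $\{|x|\ge R\}$. We call the graph \emph{standard between $r$ and $R$} if it contains every edge with an endpoint in $\{r<|x|<R\}$, and if each wired set lies in one of the two parts. Let $A$ and $B$ be the events that $\sigma$ is constant on the inner part and on the outer part, respectively.

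\begin{proposition}\label{prop:mix}
There is $L_0$, and a function $\eps(L)$ decaying faster than every power of $L$, such that for all graphs standard between $r$ and $R$ with $L=\log(R/r)\ge L_0$,
\[
\P(A\cap B)\le(1+\eps(L))\,\P(A)\,\P(B).
\]
\end{proposition}

Let $\xi$ denote the height differences within the inner part. The ratio $\P(\xi)/\P(A)$ has the form $\Phi(v)$, so it decreases under conditioning on $B$. Therefore $\P(\xi\mid B)\le(1+\eps(L))\P(\xi)$ for every $\xi$. Now let $G$ and $G'$ be standard and have the same inner part. Their laws of $\xi$ given $B$ coincide. Hence, for every wiring event $W$ in the inner part,
\begin{equation}\label{eq:mix}
\big\|\P_G(\xi\in\cdot)-\P_{G'}(\xi\in\cdot)\big\|_{\rm TV}\le2\eps(L),\qquad \P_G(W)\le\P_G(W\mid B)\le(1+\eps(L))\,\P_{G'}(W).
\end{equation}
The same holds with the inner and outer parts exchanged.

For the second estimate, let $D$ be a bounded connected smooth domain, each of whose boundary components is declared free or pinned. Let $G_\delta$ be connected graphs approximating $D$, in which the boundary vertices along the pinned components are all wired together. Let $\Theta$ be a smooth map from a neighbourhood of $\overline D$ to $\R/2\pi\Z$ that vanishes near the pinned components. Define $v_\delta$ on each edge by lifting $\Theta$ locally, rounding to $2\pi\Z$, and taking the gradient. Let $\mathcal E$ be the infimum of $\int_D|\nabla(\Theta+u)|^2$ over real functions $u$ vanishing on the pinned components.

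\begin{proposition}\label{prop:twist}
As $\delta\to0$, we have $\Phi_{G_\delta}(v_\delta)\to e^{-\mathcal E/2\kappa}$.
\end{proposition}

\subsection{Separating the scales}

To \emph{separate} the model along a circle of radius $s$ around an insertion means the following. For spins, we delete the edges joining $\{|x|<s\}$ to $\{|x|\ge s\}$. For charges, we wire the ring $\{s\le|x|<s+3\}$. Separation increases the correlation, by Lemma~\ref{lem:rsd}, and makes it a product over the resulting pieces. A disc contributes $m_O(s)$. An annulus contributes a factor $\Psi(s,s')$, and the exterior piece contributes a factor $\Psi_D(s_1,\dots,s_k)$. For spins, these factors are ratios $\Phi$ with circulation $2\pi q_j$ around the $j$-th hole. For charges, they are characteristic functions of the heights of the wired holes.

We claim that
\begin{align}
\lim_{s\to\infty}\Psi(s,Rs)&=(1+o(1))\,R^{-\gamma^2/4\pi}&&\text{as }R\to\infty,\label{eq:ann}\\
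\lim_{\delta\to0}\Psi_D(\eta_1/\delta,\dots,\eta_k/\delta)&=(1+o(1))\,F_D(y)\prod_j\eta_j^{\gamma_j^2/4\pi}&&\text{as }\eta_j\to0\text{ with bounded ratios}.\label{eq:ext}
\end{align}
For spins, apply Proposition~\ref{prop:twist} with all boundaries free. For the annulus, $\mathcal E=2\pi q^2\log R$. For the exterior piece, pass to the harmonic conjugate of the minimiser, which is constant on each boundary component. This gives
\[
\mathcal E=2\pi\sum_jq_j^2\log\frac{\CR_D(y_j)}{\eta_j}+8\pi^2\sum_{i<j}q_iq_jG_D(y_i,y_j)+o(1).
\]
For charges, let $H\in(2\pi\Z)^k$ be the heights of the holes. They are tight by \eqref{eq:flow}. By Proposition~\ref{prop:twist} with all boundaries pinned, their law converges to the one proportional to $e^{-H\cdot\mathsf CH/2\kappa}$, where $\mathsf C$ is the capacitance matrix. By Poisson summation, the limiting characteristic function is
\[
\sum_{n\in\Z^k}e^{-\frac\kappa2(\alpha+n)\cdot\mathsf C^{-1}(\alpha+n)}\Big/\sum_{n\in\Z^k}e^{-\frac\kappa2n\cdot\mathsf C^{-1}n}.
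\]
Here $\mathsf C^{-1}_{jj}=\frac1{2\pi}\log(\CR_D(y_j)/\eta_j)+o(1)$, and $\mathsf C^{-1}_{ij}=G_D(y_i,y_j)+o(1)$ for $i\ne j$. Since $|\alpha_j|<\frac12$, the terms $n=0$ dominate. This gives \eqref{eq:ext}, and \eqref{eq:ann} is the case of one concentric hole.

Now fix a large $R$, and separate along the circles of radii $s_i=R^i$, $i_0\le i\le n$, around every insertion. Put $\rho_i=R^{i+1/2}$.

\begin{lemma}\label{lem:rep}
There are independent random variables, one for each piece, and for each circle a function $\chi\in(0,1]$ of the variables of the two adjacent pieces, with the following property. Undoing the separation along a set $\mathcal C$ of circles multiplies the correlation by
\[
\E\prod_{\mathcal C}\chi\Big/\E^0\prod_{\mathcal C}\chi,
\]
where $\E^0$ refers to the same construction with all $\gamma_j=0$. The variables and functions attached to discs and annuli do not depend on $D$, $\delta$ or $n$. Moreover, $\E^0\chi\to1$ as $R\to\infty$, uniformly over the circles.
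\end{lemma}

\begin{proof}
\emph{Spins.} Around each insertion, let $\xi_i$ be the restriction of the form $\omega\in\Lambda+v$ to the ring $\{\rho_i\le|x|<\rho_i+3\}$, for $i_0-1\le i\le n$. The variable of a piece is the collection of the $\xi_i$ that it contains, with its law in the separated model. Let $K(\xi,\xi')$ be the partition function of the edges between the rings $i-1$ and $i$, given their data. After separation along $s_i$, it is replaced by a product $K^-(\xi)K^+(\xi')$. Define
\[
\chi(\xi,\xi')=\frac{K(\xi,\xi')}{K(0,0)}\cdot\frac{K^-(0)K^+(0)}{K^-(\xi)K^+(\xi')} .
\]
Lemma~\ref{lem:rsd}(a) gives $\chi\le1$. Undoing the separation multiplies the weight of the ring data by a constant times $\chi$. The constant is the same with and without circulations, and this gives the formula.

Let $W$ and $W'$ be the events $\xi_{i-1}=0$ and $\xi_i=0$. Let $\P^{\rm sep}$ and $\P$ be the centred laws before and after undoing this one separation. The definition of $\chi$ gives
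\[
\E^0\chi=\frac{\P^{\rm sep}(W)}{\P(W)}\cdot\frac{\P^{\rm sep}(W')}{\P(W'\mid W)} .
\]
Both factors are at least $1-o(1)$. For the first, use \eqref{eq:mix} between the radii $\rho_{i-1}+3$ and $s_i-2$. For the second, use it between $s_i+2$ and $\rho_i-1$.

\emph{Charges.} On each edge crossing the circle of radius $\rho_i$, write $p(u)=\int_{\R/\Z}\hat p(\xi)e^{i\xi u}d\xi$, where $\hat p>0$. Let $\xi_i$ be the collection of these Fourier variables. The regions between consecutive such circles become independent free models with boundary charges. Summing over their global shifts forces the total flux of each $\xi_i$ to equal $\alpha$ modulo $1$. Each region then contributes its partition function times a characteristic function, which is positive by Lemma~\ref{lem:rsd}(b). So the $\xi_i$ have a probability law in the separated model, and they are independent for different pieces.

Let $K(\xi,\xi')$ be the characteristic function of the region between $\rho_{i-1}$ and $\rho_i$. Wiring the ring at $s_i$ increases it to a product $K^-(\xi)K^+(\xi')$. The formula follows as before, with $\chi=K/(K^-K^+)$. Let $W$ be the event that this ring is wired. Then $\E^0\chi$ is the probability of $W$ in the free region between $\rho_{i-1}$ and $\rho_i$, divided by its probability in the union of the two adjacent pieces. We pass from one graph to the other by changing first the outer and then the inner side. By \eqref{eq:mix}, each change alters the probability by a factor $1+o(1)$.
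\end{proof}

\begin{lemma}\label{lem:chain}
Let $\xi_0,\xi_1,\dots$ be independent, and let $\chi_i=\chi_i(\xi_{i-1},\xi_i)\in(0,1]$. Suppose that $\E\chi_i\ge1-\eps$ for $i\ge2$, where $\eps\le1/8$. Then for all large $i$,
\[
\E[\chi_1\cdots\chi_i\mid\xi_i]\le2\,\E[\chi_1\cdots\chi_i]\qquad\text{almost surely}.
\]
\end{lemma}

\begin{proof}
Let $z_i=\E[\chi_1\cdots\chi_i]$ and $g_i=\E[\chi_1\cdots\chi_i\mid\xi_i]$. Dropping the last factor gives $g_i\le z_{i-1}$. Hence
\[
z_i-z_{i+1}=\E[g_i(1-\chi_{i+1})]\le\eps z_{i-1}.
\]
So if $z_i\ge z_{i-1}/2$ for one $i$, then $z_{i+1}\ge(1-2\eps)z_i$, and the same holds at all later steps. It remains to find one such $i$.

For the product $\chi_2\cdots\chi_i$, the recursion applies from the start, and from either end. Thus $\E[\chi_2\cdots\chi_i]\ge(1-2\eps)^i$. Also, under the measure weighted by this product, $\xi_1$ has density at most $2$ with respect to its original law. Choose $c>0$ with $\P(g_1\ge c)\ge3/4$. This event has weighted probability at least $1/2$, so $z_i\ge\frac c2(1-2\eps)^i$. Since $1-2\eps>\frac12$, we cannot have $z_i<z_{i-1}/2$ for all $i$.
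\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Fix $\eps\le1/8$. Lemma~\ref{lem:rep}, applied to a single circle between two annuli, gives
\[
\E\chi=\frac{\Psi(s_{i-1},s_{i+1})}{\Psi(s_{i-1},s_i)\,\Psi(s_i,s_{i+1})}\;\E^0\chi .
\]
By \eqref{eq:ann}, we can choose $R$ and then $i_0$ so that $\E\chi$ and $\E^0\chi$ are at least $1-\eps$ for all such circles.

Let $\eta$ be small, and choose $n$ with $\delta s_n\in(\eta/R,\eta]$. By passing to a subsequence, we may assume that $\delta s_n\to\eta'$. The same identity, now with \eqref{eq:ext}, shows that the outermost factor $\chi^{(j)}$ around each insertion $j$ has mean at least $1-\eps$ for small $\eta$ and $\delta$. Here we enlarge $R$ beforehand if necessary.

Start from the model separated only along the $k$ outermost circles. Its correlation is $\Psi_D(s_n,\dots,s_n)\prod_jm_j(s_n)$. Let $\Pi_j$ be the product of all the inner factors $\chi$ around insertion $j$. These products are independent. By Lemma~\ref{lem:rep}, undoing the last separations multiplies the correlation by $\Gamma/\Gamma^0$, where
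\[
\Gamma=\E\prod_j\Pi_j\chi^{(j)}\Big/\prod_j\E\Pi_j,
\]
and $\Gamma^0$ is the same quantity under $\E^0$. Use $1-\prod_j\chi^{(j)}\le\sum_j(1-\chi^{(j)})$ and Lemma~\ref{lem:chain}, which applies because $n\to\infty$. This gives $\Gamma,\Gamma^0\in[1-2k\eps,1]$. With \eqref{eq:ext}, we obtain for small $\eta$ and $\delta$
\[
\Big\langle\prod_jO_j(y_j^\delta)\Big\rangle_{D_\delta}=(1+O(\eps))\,F_D(y)\prod_jm_j(s_n)(\eta')^{\gamma_j^2/4\pi}.
\]
For one insertion at the centre of the unit disc, this reads $m_j(1/\delta)=(1+O(\eps))\,m_j(s_n)(\eta')^{\gamma_j^2/4\pi}$. Divide the two formulas and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane} and Corollary~\ref{cor:two}]
Theorem~\ref{thm:domain} for the disc of radius $\lambda$ gives the statement on $m_O$. By Lemma~\ref{lem:rsd}, the infinite volume correlation lies between the correlations in the disc of radius $\lambda N$ with free and with zero boundary condition. For neutral insertions, the preceding proof also applies to the free boundary condition. The only change is that the outer boundary changes type in Proposition~\ref{prop:twist}, so that the Neumann function replaces $G_D$ in \eqref{eq:ext}. As $\lambda\to\infty$, both limits tend to the right-hand side of \eqref{eq:plane}. For the corollary, take $N=|y|$ and pass to subsequences along which $y/|y|$ converges.
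\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chaos}]
The mixed moments are Riemann sums of the left-hand side of \eqref{eq:domain}. Let $d_j$ be one third of the distance from $y_j$ to $\partial D$ and the other points. Separating along the circles of radii $d_j$ bounds the correlation by $\prod_jm_O(d_j/\delta)$, where the factor is replaced by $1$ if $d_j=O(\delta)$. Fix $a\in(\gamma^2/4\pi,1)$. Since $m_O$ is regularly varying, Potter's bound shows that the normalised correlation is at most $C\prod_j(d_j\vee\delta)^{-a}$.

The function $\prod_jd_j^{-a}$ is locally integrable on $D^k$. Indeed, the nearest-neighbour map on the points has only cycles of length two, and $2a<2$. By dominated convergence, all mixed moments converge to those of the stated limit. These moments determine its law \cite{JSW}.
\end{proof}

\section{Sign clusters}\label{sec:clusters}

\subsection{Exploration and positive association}

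Fix a level $a\in2\pi\Z$ and put $u=\sigma-a$. Given $\sigma$, declare each bond $xy$ of weight $e^{-J(u_x-u_y)^2/2}$ \emph{open} with probability $1-e^{-2J(u_xu_y)_+}$, independently over bonds and levels. On an open path, $u$ is nonzero and of constant sign. We allow a pinned vertex, and mass terms $e^{-t(\sigma_x-a')^2/2}$. We need the following standard properties \cite{LO,Lam}.

\medskip\noindent\textbf{(S1)} \emph{Let $K$ be the union of a set $S$ and the clusters meeting it. Condition on $K$ and on the configuration in $K$. The remaining heights follow a mixture of models pinned to $a$ on $K$, with additional masses centred at $a$ next to $K$.}

Indeed, a closed bond has total weight $e^{-J(|u_x|+|u_y|)^2/2}$, and $e^{-\lambda|u|}$ is a mixture of centred Gaussian functions of $u$.

\medskip\noindent\textbf{(S2)} \emph{Suppose that the pinned value and the centres of all masses lie on the same side of $a$. Then $|u|$ and the open bonds are jointly positively associated. On any subgraph, they stochastically dominate the corresponding variables of the model pinned to $a$ outside that subgraph.}

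Indeed, given $|u|$, the signs form a ferromagnetic Ising model with couplings $J|u_x||u_y|$ and an external field of constant sign. The open bonds are its random-cluster representation. By the Griffiths inequalities, the logarithm of its partition function is supermodular in $|u|$. All other factors in the law of $|u|$ are single-site, so $|u|$ satisfies the FKG lattice condition. Finally, the random-cluster measure is positively associated and increasing in the couplings.

\medskip\noindent\textbf{(S3)} \emph{For a cluster $\mathcal K$, let $M_{\mathcal K}(f)=\delta^2\sum_{x\in\mathcal K}f(x)|u_x|$. In the setting of (S2), for $f,f'\ge0$,}
\[
\E[u(f)u(f')]\ge\E\sum_{\mathcal K}M_{\mathcal K}(f)M_{\mathcal K}(f').
\]
\emph{If all pins and masses are at level $a$, then the clusters have independent symmetric signs and equality holds.}

\subsection{Circuits}

\begin{lemma}\label{lem:rsw}
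There are $c,r_0>0$ such that the following hold at level $0$, for all $\ell,r\ge r_0$.
\begin{itemize}
\item[(a)] In $Q=[-4\ell,4\ell]^2$ with zero boundary condition, let $M$ be $\ell^{-2}$ times the sum of $|\sigma_x|$ over those $x\in[-\ell,\ell]^2$ that are joined by an open path to the complement of $[-3\ell,3\ell]^2$. Then $\P(M\ge c)\ge c$.
\item[(b)] In $\{r<|x|<2r\}$ with zero boundary condition, an open circuit surrounds the hole with probability at least $c$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Rescale by $\delta=1/\ell$. Take nonzero smooth functions $f,f'$ with values in $[0,1]$, supported in $[-1,1]^2$ and in $(-4,4)^2\setminus[-3,3]^2$ respectively. Put $Y=\sum_{\mathcal K}M_{\mathcal K}(f)M_{\mathcal K}(f')$. By (S3) and Theorem~\ref{thm:input}(b), $\E Y\ge c$. By independence of the signs and \eqref{eq:flow}, $\E(\sum_{\mathcal K}M_{\mathcal K}(f)^2)^2\le\E\sigma(f)^4\le C$, and likewise for $f'$. So $\E Y^2\le C$, and the Paley--Zygmund inequality gives $\P(Y\ge c)\ge c$. Since $Y\le M(\sum_{\mathcal K}M_{\mathcal K}(f')^2)^{1/2}$, the claim follows.

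(b) We use the theorem of K\"ohler-Schindler and Tassion \cite{KST}. It applies to any positively associated bond percolation on $\Z^2$ that is invariant under the lattice symmetries. It states that the probability of crossing a $6\ell\times2\ell$ rectangle in the long direction is at least $\psi$ of the probability of crossing it in the short direction. Here $\psi$ is a universal increasing homeomorphism of $[0,1]$.

To construct such a percolation, let each vertex independently, with probability $\lambda/\ell^2$, be the centre of a square of side $\ell$ on which $\sigma$ is pinned to $0$. For a large constant $\lambda$, a Peierls argument shows that all unpinned components are finite. It also shows that, with probability tending to one as $\nu\to\infty$ uniformly in $\ell$, the pinned squares contain a circuit in $[-\nu\ell,\nu\ell]^2$ surrounding $Q$. Sample the heights and the open bonds in each component, and call an edge open if all its bonds are. The resulting law is invariant. It is positively associated by (S2), because the conditional law is associated and decreasing in the independent pins.

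With probability at least $c$, no pinned square meets $Q$. By (a) and (S2), one of four $6\ell\times2\ell$ rectangles is then crossed in the short direction with probability at least $c$. So $[-3\ell,3\ell]\times[-\ell,\ell]$ is crossed in the long direction with probability at least some $c_1>0$. Choose $\nu$ so that the pinned circuit is absent with probability at most $c_1/2$. When it is present, the bonds in $Q$ are dominated by those of the square $[-\nu\ell,\nu\ell]^2$ with zero boundary condition. In that square, the long crossing therefore has probability at least $c_1/2$.

Now take $\ell$ of order $r/(100\nu)$. By (S2), a bounded number of such crossings can be glued into a circuit in the annulus.
\end{proof}

\section{Proof of Proposition~\ref{prop:mix}}\label{sec:mix}

Choose a vertex $x_0$ with $3r\le|x_0|\le5r$. Let $S$ be the set of vertices within distance $r'=re^{-2L}$ of $x_0$, and let $A_S$ be the event that $\sigma$ is constant on $S$. We will prove that
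\begin{equation}\label{eq:step}
\P(B\mid A_S)\ge(1-\eps_1(L))\,\P(B\mid A),
\end{equation}
where $\eps_1$ decays faster than every power.

This implies the proposition. If $r'<1$, then $S=\{x_0\}$ and we are done. Otherwise, the graph is standard between $r'$ and $r$ around $x_0$, with modulus $2L$. The corresponding outer event $B'$ is contained in $B$. By Lemma~\ref{lem:rsd}(b),
\[
\frac{\P(B\mid A_S)}{\P(B)}=\frac{\P(A_S\mid B)}{\P(A_S)}\le\frac{\P(A_S\mid B')}{\P(A_S)} .
\]
We may therefore iterate. The iteration stops after finitely many steps and gives $1+\eps(L)\le\prod_{i\ge0}(1-\eps_1(2^iL))^{-1}$.

To prove \eqref{eq:step}, we work under $\P(\cdot\mid A_S)$, with $\sigma=0$ on $S$. Put $h=\lceil L^{2/3}\rceil$ and $w=\lceil L^{1/6}\rceil$. Divide the annulus $\{Re^{-L/2}<|x|<R/4\}$ into $I\asymp L^{5/6}$ \emph{blocks} $\{\rho_i<|x|<\rho_{i+1}\}$, where now $\rho_{i+1}=2^w\rho_i$. A \emph{crossing} of block $i$ is an open path from $\{|x|\le\rho_i\}$ to $\{|x|\ge\rho_{i+1}-2\}$. We consider the $2h+1$ levels $2\pi j$ with $|j|\le h$.

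\subsubsection*{Step 1: circuits at all levels.}
Since only one value is pinned, (S2) applies at every level. Each block contains $w-1$ disjoint dyadic annuli, so Lemma~\ref{lem:rsw}(b) gives an open circuit in a given block at a given level with probability at least $1-(1-c)^{w-1}$. Outside an event of probability $I(2h+1)(1-c)^{w-1}$, every block therefore contains an open circuit at every level.

\subsubsection*{Step 2: the extreme levels.}
Let $X$ be the average of $\sigma$ over $\{R/2<|x|<R\}$. It can be written as $\langle F,\nabla\sigma\rangle$ for a flow from $S$ with $\|F\|^2\le CL$. By \eqref{eq:flow}, $\P(|X|\ge2\pi h)\le C_sL^{-s/6}$ for every $s$.

Suppose that the cluster of $S$ at level $2\pi h$ does not reach radius $R/2$. Given this cluster, $X-2\pi h$ is symmetric by (S1). So this event has probability at most $2\P(X\ge2\pi h)$. Outside an event of probability $C_sL^{-s/6}$, every block thus has a negative crossing at level $2\pi h$. By symmetry, it also has a positive crossing at level $-2\pi h$.

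\subsubsection*{Step 3: each block has a level without a crossing.}
Assume the conclusions of Steps 1 and 2. An open circuit meets every crossing of its block. So at any one level, a block cannot have crossings of both signs. Hence it has no positive crossing at level $2\pi h$, and no negative crossing at level $-2\pi h$.

Let $j$ be the least index in $[-h,h]$ for which there is no positive crossing at level $2\pi j$. Then $j>-h$, so there is a crossing on which $\sigma\ge2\pi j$. The open circuit at level $2\pi j$ meets this crossing, so the circuit is positive. Hence there is no negative crossing at level $2\pi j$ either.

\subsubsection*{Step 4: exploration.}
Independently of everything else, choose a uniform level $a_i$ for each block. Let $\tau$ be the first $i$ such that block $i$ has no crossing at level $a_i$. By Step 3, $\tau$ exists outside an additional event of probability $(1-\frac1{2h+1})^I\le e^{-cL^{1/6}}$.

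On $\{\tau=i\}$, let $K$ be the union of $\{|x|\le\rho_i\}$ and the clusters at level $a_i$ meeting it. The event $\{\tau=i\}$ is determined by the chosen levels, by $K$, and by the configuration in $K$. The set $K$ contains $S$ and the inner part, and it avoids the outer part. By (S1), the conditional law of $\sigma-a_i$ outside $K$ is a mixture of stiffenings of $\P(\cdot\mid A)$. By Lemma~\ref{lem:rsd}(b), the conditional probability of $B$ is at least $\P(B\mid A)$. This proves \eqref{eq:step}. \qed

\section{Proof of Proposition~\ref{prop:twist}}\label{sec:twist}

The upper bound follows from Lemma~\ref{lem:cut}. For the lower bound, we replace pinned regions by massive ones, and show that a large mass acts as a hard pin. The mass has to act on individual heights, so that (S2) applies. We therefore first control its small-scale part.

\subsection{The Wick square}

Consider either the free model on a polygon $\Omega$, with $U$ a finite union of dyadic squares in its interior, or the zero boundary model on a square $U$ of this form. Let $\sigma^j$ be obtained by averaging $\sigma$ over each dyadic square of side $2^{-j}$. Put
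\[
\mathcal R_n=\delta^2\sum_{x\in U}(\sigma_x-\sigma_x^n)^2 .
\]

\begin{lemma}\label{lem:wick}
For each $t>0$, the variable $W_n=e^{-\frac t2(\mathcal R_n-\E\mathcal R_n)}$ satisfies
\[
\lim_{n\to\infty}\limsup_{\delta\to0}\E(W_n-1)^2=0 .
\]
\end{lemma}

\begin{proof}
By orthogonality, $\mathcal R_n=\sum_{j\ge n}Q_j$, where $Q_j=\delta^2\sum_{x\in U}(\sigma^{j+1}_x-\sigma^j_x)^2$. Only indices with $2^{-j}\ge\delta/2$ contribute. The variable $Q_j$ is an area-weighted sum of nonnegative variables $Y_S$, indexed by the squares $S$ of side $2^{-j}$. Each $Y_S$ depends only on the gradients in $S$, and has bounded moments by \eqref{eq:flow}.

Group the squares $S$ into dyadic squares $T$ of side $2^{-\lfloor j/2\rfloor}$, and write $Q_j=\sum_TQ_T$. Let $\E^T$ be the zero boundary law in $T$. Condition on the heights on the boundaries of all the $T$. By Lemma~\ref{lem:rsd}(a), the conditional expectation of $e^{-\mu Q_T}$ is at most $\E^Te^{-\mu Q_T}$ for $\mu\ge0$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$,
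\[
\log\E e^{-\mu Q_j}\le-\mu\sum_T\E^TQ_T+C\mu^22^{-j}.
\]
Suppose that $S$ is at distance at least $2^{-3j/4}$ from $\partial T$. Then \eqref{eq:mix} applies with $L\ge cj$, and the Cauchy--Schwarz inequality gives $|\E Y_S-\E^TY_S|\le Cj^{-4}$. The other squares $S$ have total area $O(2^{-j/4})$. Hence
\[
\log\E e^{-\mu(Q_j-\E Q_j)}\le C\mu j^{-4}+C\mu^22^{-j}.
\]
H\"older's inequality with exponents $j^2$ now gives
\[
\log\E W_n^2\le C\sum_{j\ge n}\big(tj^{-4}+t^2j^22^{-j}\big),
\]
which tends to $0$ as $n\to\infty$. Since $\E W_n\ge1$ by Jensen's inequality, the lemma follows.
\end{proof}

\subsection{Two pinned levels}

\begin{lemma}\label{lem:two}
Let $\Omega$ be a polygon with free boundary. Let $U_0,U_1$ be disjoint finite unions of closed dyadic squares in its interior, and let $P_i$ be a compact subset of the interior of $U_i$. Let $Z(a)$ be the partition function with $\sigma=0$ on $P_0$ and $\sigma=a$ on $P_1$. If $g$ is Lipschitz, with $g=0$ on $U_0$ and $g=2\pi$ on $U_1$, then
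\[
\liminf_{\delta\to0}\frac{Z(2\pi)}{Z(0)}\ge\exp\Big(-\frac1{2\kappa}\int_\Omega|\nabla g|^2\Big).
\]
\end{lemma}

\begin{proof}
If $P_0$ or $P_1$ contains no vertex, the ratio is $1$. Otherwise, let $U=U_0\cup U_1$. Let $Z_t(a)$ be the partition function without pins, summed also over global shifts, with the additional weight
\[
\exp\Big(-\frac t2\delta^2\sum_{x\in U}(\sigma_x-a1_{U_1}(x))^2\Big).
\]
Let $\P_t$ be the corresponding probability measure for $a=2\pi$.

\subsubsection*{Step 1: the massive limit.}
Up to a factor independent of $a$, we have $Z_t(a)=\E[W_nY_n^a]$, where the expectation is under the free law and
\[
Y_n^a=\sum_{k\in\Z}\exp\Big(-\frac t2\delta^2\sum_{x\in U}(\sigma^n_x+2\pi k-a1_{U_1}(x))^2\Big).
\]
This is a bounded continuous function of finitely many smears, so Lemma~\ref{lem:poly} gives its limit as $\delta\to0$. For the limiting free field, $Y^a_n/\E Y_n^0$ converges in $L^2$ as $n\to\infty$, because the Neumann covariance is Hilbert--Schmidt. Lemma~\ref{lem:wick} therefore allows us to discard $W_n$. The same is true after inserting a polynomial in finitely many smears.

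It follows that smears under $\P_t$ converge, with their moments, to those of the Gaussian field with action
\[
\mathcal S_t(\varphi)=\frac1{2\kappa}\int_\Omega|\nabla\varphi|^2+\frac t2\int_U(\varphi-2\pi1_{U_1})^2,
\]
and that
\begin{equation}\label{eq:soft}
\lim_{\delta\to0}\frac{Z_t(2\pi)}{Z_t(0)}=e^{-\min\mathcal S_t}\ge\exp\Big(-\frac1{2\kappa}\int_\Omega|\nabla g|^2\Big).
\end{equation}

\subsubsection*{Step 2: the mass confines the clusters.}
Choose $d>0$ such that the $6d$-neighbourhood of $P_i$ lies in $U_i$. Let $E$ be the event that, for $i=0,1$, all clusters at level $2\pi i$ meeting $P_i$ stay within distance $5d$ of $P_i$. We claim that
\begin{equation}\label{eq:conf}
\lim_{t\to\infty}\liminf_{\delta\to0}\P_t(E)=1 .
\end{equation}
By the symmetry $\sigma\mapsto2\pi-\sigma$, it suffices to treat $i=0$. Both mass centres lie on the same side of level $0$, so (S2) and (S3) apply.

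Put $\ell=t^{-1/2}$. For a square $S$ of side $2\ell$, let $\hat S\subset U_0$ be the concentric square of side $8\ell$. Let $\mathcal F_S$ be the following increasing event: inside $\hat S$, an open circuit surrounds $S$, and its cluster $\mathcal K$ satisfies $M_{\mathcal K}(\ell^{-2}1_S)\ge c$. In $\hat S$ with zero boundary condition and no mass, $\mathcal F_S$ has probability at least $c$ by Lemma~\ref{lem:rsw} and (S2). Indeed, the clusters counted in part (a) all meet the circuit given by part (b).

After rescaling $\hat S$ by $\ell$, the mass equals $1$. By Lemma~\ref{lem:wick}, the massive weight is a constant times $W_n\exp(-\frac12\|\sigma^n\|_{L^2}^2)$, where $n$ can be fixed so that $W_n$ is close to $1$ in $L^2$. The second factor is at most $1$, and it is bounded below in probability by \eqref{eq:flow}. So $\mathcal F_S$ also has probability at least $c$ in the massive zero boundary square. By (S2), $\P_t(\mathcal F_S)\ge c$ for small $\delta$, with $c$ independent of $t$.

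Let $S,S'$ be such squares, meeting the sets at distance $d$ and $4d$ from $P_0$ respectively. An open path from $S$ to $S'$ meets the circuits of $\mathcal F_S$ and $\mathcal F_{S'}$. By (S2) and (S3),
\[
c^4\,\P_t(S\leftrightarrow S')\le c^2\,\P_t(S\leftrightarrow S',\mathcal F_S,\mathcal F_{S'})\le\E_t\big[\sigma(\ell^{-2}1_S)\,\sigma(\ell^{-2}1_{S'})\big].
\]
By Step 1, the right-hand side converges to the corresponding Gaussian second moment. Inside $U_0$, the Gaussian mean solves $(-\Delta+\kappa t)\psi=0$, and so does the covariance away from its source. By the maximum principle, the limit is at most $Ce^{-c/\ell}$, where the constants depend on $d$. A cluster that violates $E$ joins one of $O(\ell^{-4})$ such pairs. This proves \eqref{eq:conf}.

\subsubsection*{Step 3: comparison with hard pins.}
On $E$, let $K_i$ be the union of $P_i$ and the clusters at level $2\pi i$ meeting it. Decompose $Z_t(2\pi)\P_t(E)$ according to $K_0$, $K_1$, and the configuration on them, measured relative to the levels $0$ and $2\pi$. As in (S1), also decompose the weight of each closed boundary bond into Gaussians. This gives
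\[
Z_t(2\pi)\P_t(E)=\int Z^\zeta(2\pi)\,\nu(d\zeta),\qquad Z_t(0)\ge\int Z^\zeta(0)\,\nu(d\zeta).
\]
The positive measure $\nu$ is the same in both formulas, since the explored weights involve only heights relative to the two levels. Here $Z^\zeta(a)$ is a partition function with $\sigma=0$ on $K_0$ and $\sigma=a$ on $K_1$. It has additional masses centred at $0$ in $U_0$, and at $a$ in $U_1$.

Each additional term is a quadratic form in $\sigma_x-\sigma_{P_0}$ or in $\sigma_x-\sigma_{P_1}$. So this model is a stiffening of the one that defines $Z(a)$. Lemma~\ref{lem:rsd}(a) gives $Z^\zeta(2\pi)/Z^\zeta(0)\le Z(2\pi)/Z(0)$. Therefore
\[
\frac{Z(2\pi)}{Z(0)}\ge\P_t(E)\,\frac{Z_t(2\pi)}{Z_t(0)} .
\]
Let $\delta\to0$ and then $t\to\infty$, using \eqref{eq:soft} and \eqref{eq:conf}.
\end{proof}

\subsection{Conclusion}

\subsubsection*{Lower bound.}
Changing $\Theta$ within its class changes $v_\delta$ by an element of $\Lambda(G_\delta)$. So, given $\eta>0$, we may assume that $\int_{D'}|\nabla\Theta|^2\le\mathcal E+\eta$ on a neighbourhood $D'$ of $\overline D$. Let $D_1\subset D'$ be a compact neighbourhood of $\overline D$, and let $\vartheta\in[0,2\pi)$ represent $\Theta$.

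Pin every vertex with $\vartheta\notin[3\eta,2\pi-3\eta]$ to its rounded value. This passes to a sublattice, so it decreases $\Phi(v_\delta)$. For small $\delta$, the unpinned vertices and their neighbours lie in $D_1\cap\{2\eta\le\vartheta\le2\pi-2\eta\}$. Choose a finite disjoint union of polygons $\Omega$ that contains this set in its interior and is contained in $D'\cap\{\eta<\vartheta<2\pi-\eta\}$. On $\Omega$, the function $\vartheta$ is a single-valued lift of $\Theta$. Put
\[
P_0=D_1\cap\{2\eta\le\vartheta\le3\eta\},\qquad P_1=D_1\cap\{2\pi-3\eta\le\vartheta\le2\pi-2\eta\}.
\]
Adding the remaining edges of $\Omega$, and the remaining pins in $P_0$ and $P_1$, is a further stiffening. Hence $\Phi_{G_\delta}(v_\delta)$ is at least the product, over the polygons of $\Omega$, of the ratios $Z(2\pi)/Z(0)$.

Apply Lemma~\ref{lem:two} with $U_0\subset\{\vartheta<4\eta\}$ and $U_1\subset\{\vartheta>2\pi-4\eta\}$. For $g$, take the function $2\pi(\vartheta-4\eta)/(2\pi-8\eta)$, truncated to $[0,2\pi]$. This gives
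\[
\liminf_{\delta\to0}\Phi_{G_\delta}(v_\delta)\ge\exp\Big(-\frac{\mathcal E+\eta}{2\kappa(1-4\eta/\pi)^2}\Big),
\]
and we let $\eta\to0$.

\subsubsection*{Upper bound.}
Let $F$ be a smooth divergence-free vector field near $\overline D$ that vanishes near the free boundary components. Let $F_\delta(e)$ be its flux through the edge dual to $e$. Then $F_\delta$ is orthogonal to the gradient of every real function that vanishes on the pinned set. In particular $F_\delta\perp\Lambda(G_\delta)$, and $\langle F_\delta,v_\delta\rangle\to\int_DF\cdot\nabla\Theta$.

Let $\Lambda^s\supset\Lambda(G_\delta)$ be the lattice of the law $\E^s$ in Lemma~\ref{lem:cut}. It contains $v_\delta$. Completing the square turns a linear tilt into a real shift, so Lemma~\ref{lem:rsd}(a) gives
\[
e^{\langle F_\delta,v_\delta\rangle}\,\Phi_{G_\delta}(v_\delta)
=\frac{\sum_{\omega\in\Lambda(G_\delta)+v_\delta}e^{\langle F_\delta,\omega\rangle}\prod_ep(\omega_e)}{\sum_{\omega\in\Lambda(G_\delta)}\prod_ep(\omega_e)}
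\le\E^se^{\langle F_\delta,\omega\rangle}.
\]
For Bessel heights, this is applied on the subdivided graph before taking the limit. By Lemma~\ref{lem:cut},
\[
\limsup_{\delta\to0}\log\Phi_{G_\delta}(v_\delta)\le\frac\kappa2\int_D|F|^2-\int_DF\cdot\nabla\Theta .
\]
Let $\Theta_*$ be the minimiser defining $\mathcal E$. Then $\int_DF\cdot\nabla\Theta=\int_DF\cdot\nabla\Theta_*$. The field $\nabla\Theta_*$ is divergence-free and tangent to the free components, so it is an $L^2$ limit of admissible fields $F$. Letting $F\to\nabla\Theta_*/\kappa$ gives the upper bound $-\mathcal E/2\kappa$. This completes the proof of Proposition~\ref{prop:twist}. \qed

\begin{thebibliography}{99}
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.
\bibitem{BPR} R. Bauerschmidt, J. Park and P.-F. Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52 (2024), 1253--1359 and 1360--1398.
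\bibitem{Ber} V. L. Berezinskii. Destruction of long-range order in one-dimensional and two-dimensional systems having a continuous symmetry group I. \emph{Sov. Phys. JETP} 32 (1971).
\bibitem{vEL} D. van Engelenburg and M. Lis. An elementary proof of phase transition in the planar XY model. \emph{Comm. Math. Phys.} 399 (2023).
\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, North-Holland, 1975.
\bibitem{Fal} P. Falco. Critical exponents of the two dimensional Coulomb gas at the Berezinskii--Kosterlitz--Thouless transition. arXiv:1311.2237.
\bibitem{FS} J. Fr\"ohlich and T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981), 527--602.
\bibitem{JSW} J. Junnila, E. Saksman and C. Webb. Imaginary multiplicative chaos: moments, regularity and connections to the Ising model. \emph{Ann. Appl. Probab.} 30 (2020).
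\bibitem{KST} L. K\"ohler-Schindler and V. Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.} 172 (2023).
\bibitem{KT} J. M. Kosterlitz and D. J. Thouless. Ordering, metastability and phase transitions in two-dimensional systems. \emph{J. Phys. C} 6 (1973).
\bibitem{Lam} P. Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.
\bibitem{LO} P. Lammers and S. Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. \emph{Probab. Theory Related Fields} 188 (2024).
\bibitem{Lup} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).
\bibitem{OA1} OpenAI. BKT universality for height and planar spin fields. Preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI. The critical correlation exponent of the planar XY model. Preprint, September 2026, github.com/openai/math.
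\bibitem{OA3} OpenAI. Critical logarithmic corrections and BKT scaling for the planar XY model. Collection of preprints (result 216), 2026, github.com/openai/math.
\bibitem{Par} J. Park. Central limit theorem for multi-point functions of the 2D Discrete Gaussian model at high temperature. arXiv preprint, November 2022.
\bibitem{PW} J. Park and W. Wu. Two dimensional Villain model in the BKT phase. arXiv:2610.10083.
\bibitem{RSD} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017).
\end{thebibliography}

\end{document}
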